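\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Prob}{\mathbf{P}}

\title{On primitive roots among the values of a quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Sun conjectured that every prime $p$ has a primitive root $x^2+1<p$. Weil's bound reaches only $x\ll p^{1/2+\epsilon}$. We prove that any quadratic polynomial with non-zero discriminant takes a value of order at least $(p-1)/2$ at some $|x|\le\exp((\log\log p)^{140})$, for every large prime $p$. In the same range $a(x^2+1)$ takes a value that is a primitive root, for every quadratic non-residue $a$.
\end{abstract}
\textit{AMS Codes: 11L40, 11A07}

\section{Introduction}

The least primitive root $g(p)$ of a prime $p$ satisfies $g(p)\ll p^{1/4+\epsilon}$, by a theorem of Burgess~\cite{Burgess}. Grosswald's conjectured inequality $g(p)<\sqrt p-2$ was proved for $p>3.67\times10^{71}$ by Cohen, Oliveira e Silva and Trudgian~\cite{COT}; see~\cite{Bagger} for later progress. The zero-free half-plane recently obtained in~\cite{OpenAI}, together with the work of Shoup~\cite{Shoup} and Martin~\cite{Martin}, now bounds $g(p)$ by a power of $\log p$.

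Much less is known when the primitive root has to be a value of a quadratic polynomial $f$. Its existence is studied in~\cite{BCST}. Sun~\cite{Sun} conjectured that every prime $p$ has a primitive root
\begin{equation}\label{sun}
  x^2+1<p .
\end{equation}
Weil's bound gives a primitive root $f(x)$ with $x\ll p^{1/2+\epsilon}$, which just misses~(\ref{sun}). For irreducible $f$, Burgess' method does not apply, and $\sum\chi(f(x))$ is not governed by any known $L$-function. We know of no earlier result, even on the Generalised Riemann Hypothesis, that gives for all $p$ a value of order $\gg p$ with $x<p^{1/2-\epsilon}$. The square-root barrier was recently passed for Paley cliques~\cite{Paley}, but here all the prime factors of $p-1$ have to be dealt with at once.

We replace $p^{1/2+\epsilon}$ by
\[
  Z(p)=\exp\bigl((\log\log p)^{140}\bigr).
\]

\begin{thm}\label{T1}
Let $f\in\mathbb Z[x]$ be quadratic with non-zero discriminant, let $p>p_0(f)$ be prime, and let $a$ be any integer not divisible by $p$. Then there is an integer $x$ with $|x|\le Z(p)$ such that $af(x)$ has order $p-1$ or $(p-1)/2$ modulo $p$.
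\end{thm}

\begin{thm}\label{T2}
Suppose in addition that $f$ is monic and takes an even value. Then $x$ can be chosen so that $af(x)$ is a primitive root if $a$ is a quadratic non-residue, and so that $af(x)$ has order $(p-1)/2$ if $a$ is a quadratic residue.
\end{thm}

\begin{cor}
For every large prime $p$, some $x^2+1$ with $0\le x\le Z(p)$ generates the quadratic residues modulo $p$. If $p\equiv3\pmod4$, then $-(x^2+1)$ is a primitive root for this $x$.
\end{cor}

Thus we obtain far more than~(\ref{sun}) asks as regards size, but lose a factor $2$ in the order. We do not prove Sun's conjecture itself; \S\ref{sec:end} explains the obstacle. Both theorems come from the following equidistribution result.

\begin{thm}\label{T3}
Let $f$ be as in Theorem~\ref{T1}, let $B>0$, and let $p>p_0(f,B)$. There are $\kappa\in\mathbb F_p^*$ and a non-empty finite family $(x_i,w_i)_{i\in I}$ in $\mathbb Z\times\mathbb F_p^*$, with $|x_i|\le Z(p)$ and $f(x_i)\equiv\kappa w_i^2\pmod p$, such that
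\[
  \Bigl|\sum_{i\in I}\chi(w_i)\Bigr|\le |I|(\log p)^{-B}
\]
for every non-principal character $\chi$ modulo $p$. If $f$ is as in Theorem~\ref{T2}, one may take $\kappa=1$.
\end{thm}

The proof starts from the classical identity
\begin{equation}\label{id}
  f(c)f(c+d)=d^2f\bigl(c+f(c)/d\bigr)\qquad(f\text{ monic}).
\end{equation}
Identities of this type were applied to the Liouville function by Ter\"av\"ainen~\cite{Ter}. We join $c$ to $c+d$ for certain divisors $d$ of $f(c)$. We then show that the factor $d^2$ equidistributes the last value in~(\ref{id}), whatever the residues of $f(c)$ and $f(c+d)$ may be. Divisibility graphs of this kind go back to Matom\"aki, Radziwi\l\l\ and Tao~\cite{MRT} and Tao~\cite{Tao}. Their analysis by closed walks is due to Helfgott and Radziwi\l\l~\cite{HR}, and the use of steps with many prime factors to Pilatte~\cite{Pilatte}. We understand that related graphs occur in OpenAI's 2026 preprints. No result on such graphs is assumed here. The only input that is not classical is Theorem~\ref{T4}, which we quote from the preprint~\cite{OpenAI}.

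In \S\ref{sec:char} we fix parameters and bound a character sum over primes. We define the graph in \S\ref{sec:graph} and count its closed walks in \S\ref{sec:walks}. Theorems~\ref{T1}--\ref{T3} are deduced in \S\ref{sec:sieve}.

\section{A character sum over primes}\label{sec:char}

Write $f=f_2x^2+f_1x+f_0$ and $\delta=f_1^2-4f_2f_0$, and put $M=8|f_2\delta|$. Implied constants may depend on $f$ and $B$, and $p$ is large in terms of these. Set
\[
  j=\lceil5(B+1)\log\log p\rceil,\quad t=j^4,\quad P=\exp(t^{10}),\quad k=4t^{11},\quad X=\lceil\exp(k^3)\rceil .
\]
Then $P$ exceeds any fixed power of $\log p$, and $X^3\le Z(p)=p^{o(1)}$. Let $\PP$ be the set of primes $\ell\equiv1\pmod M$ with $P<\ell\le P^2$, and let $\sigma=\sum_{\ell\in\PP}1/\ell$. Since $\sigma\to(\log2)/\phi(M)$, we have $1\ll\sigma\le1$.

\begin{thm}[OpenAI~\cite{OpenAI}]\label{T4}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
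\end{thm}

By the explicit formula, a non-principal character $\chi$ modulo $m$ therefore satisfies
\begin{equation}\label{pnt}
  \sum_{\ell\le x,\ \ell\text{ prime}}\chi(\ell)\ll x^{7/8}\log^2(mx).
\end{equation}
We use this only in the next lemma. As usual, $e(\theta)=\exp(2\pi i\theta)$.

\begin{lem}\label{bil}
Let $\psi$ be a non-principal character modulo $p$, let $\theta\in\mathbb R$, and let $|\beta_z|\le1$. Then
\[
  \sum_{y,z\in\PP}\frac{\psi(y)\beta_z\,e(\theta yz)}{yz}\ll P^{-1/250}.
\]
\end{lem}

\begin{proof}
Split the sum into $O(\log^2P)$ blocks $Y_1<y\le2Y_1$, $Y_2<z\le2Y_2$. Put $Q=P^{1/100}$. By Dirichlet's theorem, $\theta=h/q+\eta$ with $(h,q)=1$, $q\le Y_1Y_2/Q$ and $|\eta|\le Q/(qY_1Y_2)$.

If $q>Q$, Vinogradov's bilinear estimate~\cite[Lemma 13.8]{IK} bounds the block by
\[
  \ll(Y_1Y_2)^{-1/2}\bigl(Y_1Y_2/q+Y_1+Y_2+q\bigr)^{1/2}\log P\ll Q^{-1/2}\log P .
\]
If $q\le Q$, fix $z$ and split $y$ into at most $q$ classes modulo $qM$. The product of $\psi$ with any character modulo $qM$ is non-principal, so~(\ref{pnt}) applies in each class. The function $e(\eta yz)/y$ has size and total variation $O(Q/Y_1)$. By partial summation the block is $\ll Q^2Y_1^{-1/8}\log^2p\ll P^{-1/10}$.
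\end{proof}

\section{A graph on the integers}\label{sec:graph}

Call a set $T\subset\PP$ \emph{generic} if, for each $\ell\in T$, distinct subsets of $T\setminus\{\ell\}$ have distinct products modulo $\ell$. Subsets of generic sets are generic.

\begin{lem}\label{gen}
Let $T$ be generic with $|T|\le2t$. The sum of $1/y$ over those $y\in\PP$ for which $y\in T$, or $T\cup\{y\}$ is not generic, is at most $P^{-1/2}$.
\end{lem}

\begin{proof}
Suppose $y\notin T$ and $T\cup\{y\}$ is not generic. Then there are products $m,m'$ of subsets of $T$ such that either $y\mid m-m'\ne0$, or $ym\equiv m'\not\equiv0\pmod\ell$ for some $\ell\in T$. Given $m$ and $m'$, the first case allows at most $4t$ primes $y$. The second allows one class modulo each $\ell$. The sum is therefore $\ll16^t\,t(\log P)/P$.
\end{proof}

For an integer $n$, let $S(n)$ be the set of primes in $\PP$ that divide $n$. We write $\Prob$ and $\mathbf E$ for probability and expectation when the residues of $n$ modulo the primes of $\PP$ are independent and uniform.

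\begin{lem}\label{trans}
Let $b_v\in\mathbb Z$ and $S_v\subset\PP$ be given for at most $5k$ indices $v$. Let $\mathcal E$ be the event that $S(n+b_v)=S_v$ for all $v$. In any interval of length $X$, the number of $n$ in a given class modulo $M$ that satisfy $\mathcal E$ is $(X/M)\bigl(\Prob(\mathcal E)+O(\exp(-2k^2))\bigr)$.
\end{lem}

\begin{proof}
Modulo a prime of $\bigcup S_v$, the event confines $n$ to one class or is impossible. Modulo any other $\ell\in\PP$ it excludes at most $5k$ classes. Treat these exclusions by inclusion--exclusion, truncated at $k^2$ primes. The truncation error in the density is at most $(5k)^{k^2}/(k^2)!$. At most $(1+5kP^2)^{k^2}\le X^{1/2}$ progressions occur, and each is counted with error $O(1)$.
\end{proof}

Call $n$ \emph{marked} if $|S(n)|=t$. Call $(n,d)$ a \emph{triple} if
\begin{itemize}
\item $d$ is a product of $t-j$ distinct primes of $\PP$, and $d\mid n$;
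\item its three \emph{members} $n$, $n+d$, $n+2d$ are marked;
\item $S(n)\cup S(n+d)\cup S(n+2d)$ is generic.
\end{itemize}
A prime of $\PP$ that divides two members divides $d$, so this union has $t+2j$ elements. An integer is a member of at most $3\cdot2^t$ triples. Put
\[
  \rho=\frac{\sigma^t}{t!},\qquad \Delta=\binom tj\frac{\sigma^{2j}}{(j!)^2}\ge(j\sigma^2)^j\ge64^j .
\]

By Lemma~\ref{trans}, an interval $J$ of length $X$ contains $O(\rho X)$ marked integers. To count triples, choose their $t+2j$ primes one at a time and use Lemmas~\ref{gen} and~\ref{trans}. The number with $n\in J$ and $n$ in a given class modulo $M$ is
\begin{equation}\label{many}
  \gg X\,\frac{(\sigma-P^{-1/2})^{t+2j}}{(t-j)!\,(j!)^3}\prod_{\ell\in\PP}\Bigl(1-\frac3\ell\Bigr)\gg\Delta\rho X .
\end{equation}
Our main estimate is the following.

\begin{thm}\label{T5}
Let $0\le u<u'\le2$ be integers, let $J$ be an interval of length $X$, and let $\psi$ be a non-principal character modulo $p$. For arbitrary functions $\Phi,\Psi\colon\mathbb Z\to\mathbb C$ bounded by $1$,
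\[
  \sum_{(n,d)\text{ a triple},\ n\in J}\Phi(n+ud)\Psi(n+u'd)\psi(d)\ll0.8^j\Delta\rho X .
\]
\end{thm}

\section{Closed walks}\label{sec:walks}

Define a bounded operator $A$ on $\ell^2(\mathbb Z)$ by setting $A(n+ud,n+u'd)=\psi(d)$ for each triple $(n,d)$, all other entries being zero. Let $H=AA^*$. The entry $H^k(n,n)$ is a sum over closed walks of $2k$ steps from $n$. Each step passes from one member of a triple to another.

We keep track of the third member as well. The \emph{places} of a walk are $0,1,1^*,\dots,2k,(2k)^*$, where $s^*$ stands for the third member at step $s$. The places $s$ and $s^*$ have \emph{time} $s$. An \emph{itinerary} $W$ assigns to each place $v$ a set $S_v\subset\PP$ of size $t$, subject to the following conditions. For $1\le s\le 2k$, the sets $S_{s-1},S_s,S_{s^*}$ meet pairwise in one and the same set $D_s$ of size $t-j$, and their union is generic.

Let $d_s$ be the product of $D_s$. The \emph{offsets} $b_v$ are the positions of the places relative to the starting point. Thus $b_0=0$, and $b_s-b_{s-1}$ and $b_{s^*}-b_{s-1}$ are distinct multiples of $d_s$. The multipliers lie in $\{\pm1,\pm2\}$ and depend only on $u$, $u'$ and the parity of $s$.

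We say that $n$ \emph{follows} $W$ if $S(n+b_v)=S_v$ for all $v$, and write $\Prob(W)$ for the probability of this. We call $W$ \emph{closed} if $b_{2k}=0$. With $\psi(W)=\psi(d_1)\overline\psi(d_2)\cdots\overline\psi(d_{2k})$ we have
\begin{equation}\label{trace}
  \mathbf E\,H^k(n,n)=\sum_{W\text{ closed}}\psi(W)\Prob(W).
\end{equation}

A prime \emph{enters} at step $s$ if it lies in $(S_s\cup S_{s^*})\setminus D_s$. A \emph{run} of $\ell$ is a maximal interval $[s_1,s_2]$ such that $\ell\in S_s$ for $s_1\le s\le s_2$; its \emph{length} is $s_2-s_1$. A prime is \emph{solitary} if it is not in $S_0$, enters exactly once, and has a run of odd length ending before time $2k$. A solitary prime divides $d_s$ exactly when $s_1<s\le s_2$, and so contributes $\psi(\ell)^{\pm1}$ to $\psi(W)$. Call $W$ \emph{rich} if it has at least $3k$ solitary primes, and \emph{poor} otherwise.

\begin{lem}\label{poor}
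We have $\sum_{W\text{ poor}}\Prob(W)\le(12\cdot0.8^j\Delta)^{2k}$.
\end{lem}

\begin{proof}
Call step $s$ \emph{old} if some prime entering at step $s$ has occurred at an earlier time. Let $o_s$ be the number of runs of odd length that end at time $s-1$. If there are $K$ old steps, there are at most $2jK$ entries of primes that have occurred before. A run counted in $\sum o_s$ whose prime is not solitary either starts at time $0$, or starts with such an entry, or is the first run of a prime that later makes such an entry. Hence $\sum o_s\le3k+t+4jK$ when $W$ is poor.

Put $z_s=16^j2^{-o_s}$ if step $s$ is old, and $z_s=2^{-o_s}$ otherwise. Then
\begin{equation}\label{tilt}
  \sum_{W\text{ poor}}\Prob(W)\le2^{3k+t}\sum_W\Prob(W)\,z_1\cdots z_{2k}.
\end{equation}
Fix an itinerary up to time $s-1$, and condition on $n$ following it. Let $m$ be the number of primes of $S_{s-1}$ whose current run has so far odd length. We bound the sum, over all choices of step $s$, of $z_s$ times the conditional probability.

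Consider first the steps that are not old. The residues of $n$ modulo the primes $\ell$ not yet seen remain independent, and each is uniform on at least $\ell-5k$ classes. For a given $D_s$, these steps therefore have total probability at most $2\sigma^{2j}/(j!)^2$. By Maclaurin's inequality, the mean of $2^{-o_s}$ over the $\binom tj$ choices of $D_s$ is at most $(1-m/(2t))^j$. These steps contribute at most $2\Delta(1-m/(2t))^j$.

For old steps, note that a step followed by a given $n$ is determined by $D_s$. Suppose that a given prime $\ell$ enters at a given one of the places $s,s^*$. This fixes $d_s$ modulo $\ell$. Since $S_{s-1}\cup\{\ell\}$ must be generic, it fixes $D_s$. Each $n$ thus follows at most $2(t+4jk)\le2^j$ old steps, and these contribute at most $32^j\le2^{-j}\Delta$.

Step $s$ therefore contributes at most $3\Delta(1-m/(2t))^j$. The next value $m'$ of $m$ satisfies $m'\ge t-m-j$, so
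\[
  \Bigl(1-\frac m{2t}\Bigr)\Bigl(1-\frac{m'}{2t}\Bigr)\le\Bigl(\frac34+\frac j{4t}\Bigr)^2\le0.8^2 .
\]
Taking the steps two at a time, we find that the last sum in~(\ref{tilt}) is at most $(3\cdot0.8^j\Delta)^{2k}$. Since $2^{3k+t}\le4^{2k}$, the lemma follows.
\end{proof}

\begin{lem}\label{rich}
We have $\bigl|\sum_{W\text{ closed and rich}}\psi(W)\Prob(W)\bigr|\le1$.
\end{lem}

\begin{proof}
We discard any $W$ in which two places have the same offset but different sets, since then $\Prob(W)=0$. For the others, let $V$ consist of the first place with each offset. A non-zero difference of offsets is less than $P^{3t}$ in size, so it has at most $3t$ prime factors in $\PP$.

\medskip\noindent\emph{Removing the non-divisibility conditions.}
Let $\mathcal D$ be the event that $\ell\mid n+b_v$ whenever $\ell\in S_v$. Its probability is $0$ or $\pi(W)=\prod_{\ell\in\bigcup S_v}1/\ell$. Let $Y$ be the number of pairs $(\ell,v)\in\PP\times V$ with $\ell\mid n+b_v$ and $\ell\notin S_v$. Then $n$ follows $W$ exactly when $\mathcal D$ holds and $Y=0$. We claim that
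\begin{equation}\label{moment}
  \mathbf E\bigl(1_{\mathcal D}\,3^Y\bigr)\le\pi(W)\exp\bigl(O(k^{3/2}t)\bigr).
\end{equation}

Let $\mu_\ell$ be the number of $v\in V$ with $\ell\mid n+b_v$, so that $Y\le\sum\mu_\ell$. We always have
\[
  \sum_\ell\mu_\ell(\mu_\ell-1)\ll k^2t,\qquad
  \mu_\ell\le(1+\sqrt k)\,1_{\mu_\ell\ge1}+\mu_\ell(\mu_\ell-1)/\sqrt k .
\]
Apply the second inequality to the primes that lie in $\bigcup S_v$ or divide a non-zero difference of offsets. The terms $\mu_\ell(\mu_\ell-1)/\sqrt k$ add up to $O(k^{3/2}t)$. So do the terms $1+\sqrt k$ that come from the at most $5jk$ primes of $\bigcup S_v$.

The residues modulo all other primes are independent of $\mathcal D$ and of each other. The $O(k^2t)$ such primes that divide a difference contribute to the expectation a factor at most
\[
  \bigl(1+3^{1+\sqrt k}\,5k/P\bigr)^{O(k^2t)}\ll1 .
\]
The remaining primes have $\mu_\ell\le1$, and contribute at most $\prod(1+10k/\ell)\le\exp(10k)$. This proves~(\ref{moment}).

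Put $G=kt^7$. The Bonferroni inequalities give
\begin{equation}\label{bonf}
  1_{Y=0}=\sum_{g<G}(-1)^g\binom Yg+O\bigl(2^{-G}3^Y\bigr).
\end{equation}
Up to renaming the primes there are $\exp(O(kt\log k))$ itineraries. As $\sigma\le1$, this also bounds $\sum_W\pi(W)$. Since $k^{3/2}t=2kt^{13/2}$, the error term in~(\ref{bonf}) contributes $o(1)$ in total.

\medskip\noindent\emph{Diagrams.}
Expand $\binom Yg$ as a sum over sets $E$ of $g$ pairs $(\ell,v)$. Replace the primes occurring in $W$ or $E$ by labels $1,\dots,R$, where $R\le5jk+G$. We obtain a \emph{diagram}. It consists of the sets of labels $S_v$, the set $E$, and the partition of the places according to their offsets. In this partition $0$ and $2k$ lie together, and $S_v$ is constant on each class. Runs and solitary labels depend only on the diagram.

There are $\exp(O(G\log k))$ diagrams. Each contributes $\pm\Sigma/R!$, where
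\[
  \Sigma=\sum\frac{\psi(W)}{\ell_1\cdots\ell_R}.
\]
The sum is over distinct primes $\ell_1,\dots,\ell_R\in\PP$ such that
\begin{itemize}
\item[(a)] each union $S_{s-1}\cup S_s\cup S_{s^*}$ is generic;
\item[(b)] two offsets are equal exactly when the partition says so;
\item[(c)] for each label $i$, the offsets $b_v$ with $i\in S_v$ or $(i,v)\in E$ are congruent modulo $\ell_i$.
\end{itemize}
Put $r=k/t^2=4t^9$. Since $r\log P=kt^8=Gt$, it is enough to prove that $|\Sigma|\le P^{-r/1000}$.

There are at least $3k$ solitary labels. Their runs end at fewer than $2k$ different times, and at most $j$ end at any one time. Hence there are at least $k/j$ times at which two of these runs end. Choose such a \emph{couple} of labels for each of these times. One of its two runs, say $[s_1,s_2]$, contains the other. The \emph{span} of the couple is the set of steps $s_1,\dots,s_2+1$, and no other step involves either label. A step lies in at most $t+2j\le2t$ spans. Since spans are intervals and $k/(2jt)\ge r$, we can select $r$ couples with pairwise disjoint spans.

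\medskip\noindent\emph{Case 1: at least $r/2$ selected couples have a label occurring in $E$.}
For each of these couples choose a pair $(i,v)\in E$ with $i$ in the couple, and let $[s_1,s_2]$ now be the run of $i$. Since $i\notin S_v$, the time of $v$ is at most $s_1$ or at least $s_2+1$.

Suppose that the first alternative holds for $r/4$ couples. By (b) and (c), $\ell_i$ divides the non-zero integer $b_v-b_{s_1}$. This integer depends only on $d_1,\dots,d_{s_1}$, so it involves neither $\ell_i$ nor the primes chosen from later spans. Fix all primes except these $r/4$, and then choose these in order of time. Each has at most $3t$ possible values. Hence $|\Sigma|\le(3t/P)^{r/4}$.

If the second alternative holds for $r/4$ couples, use $b_v-b_{s_2}$ instead and choose the primes in the reverse order.

\medskip\noindent\emph{Case 2: there are $r/2$ selected couples with no label occurring in $E$.}
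Fix all primes outside these couples. Denote the primes of a couple by $y$ and $z$, where the run of $z$ contains that of $y$. Each $d_s$ is then a constant multiple of $1$, $z$ or $yz$, for at most one couple.

Condition (c) holds automatically for $y$ and $z$. For the other labels it is a system of linear congruences in the offsets, to fixed moduli. By M\"obius inversion on the lattice of partitions, the indicator of (b) is a linear combination of indicators of systems of linear equations in the offsets. The absolute values of the coefficients sum to at most $(5k)!$. Detect all these congruences and equations by additive characters. At the cost of a factor $(5k)!$, this replaces (b) and (c) by a constant phase and a factor $e(\theta_1z+\theta_2yz)$ for each couple.

Since the spans are disjoint, (a) restricts each couple separately. So does the requirement that $y$ and $z$ differ from each other and from the fixed primes. If the fixed primes violate (a), the sum is empty. Otherwise Lemma~\ref{gen}, applied at most twice for each step, shows that the excluded pairs have $\sum1/(yz)\ll kP^{-1/2}$. The couple contributes $\psi(y)^{\pm1}\psi(z)^{\pm1}$ to $\psi(W)$. By Lemma~\ref{bil}, the sum over any one couple is thus $O(P^{-1/250})$.

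It remains to make the $r$ variable primes distinct. We do this by a second M\"obius inversion, at a cost of $r!$. In each term, the couples none of whose primes is identified with another prime factor out, and are estimated as above. The other couples are estimated trivially. A block of $h\ge2$ identified primes gives $\sum_{\ell\in\PP}\ell^{-h}\le P^{-h/2}$, so each such couple saves at least $P^{-1/2}$. Summing over the fixed primes, we obtain
\[
  |\Sigma|\le(5k)!\,r!\,\bigl(O(P^{-1/250})\bigr)^{r/2}\le P^{-r/1000}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
Put $\lambda=13\cdot0.8^j\Delta$. There are at most $P^{2t}(2^tP^{4j})^{2k}\le\exp(k^2)$ itineraries. By~(\ref{trace}) and Lemmas~\ref{trans}--\ref{rich},
\[
  \sum_{n\in J}H^k(n,n)\le\lambda^{2k}X .
\]
Put $N=\lceil2P^{2t}\rceil$, so that $2d\le N$ in every triple. Replacing the condition $n\in J$ by $n+ud\in J$ changes the sum in the theorem by $O(2^tN)$. Split $J$ into intervals $J'$ of length $N$, the last possibly shorter. Let $A_{J'}$ consist of the rows of $A$ indexed by $J'$.

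For a unit vector $\xi$ supported on $J'$ we have
\[
  \langle H\xi,\xi\rangle^k\le\langle H^k\xi,\xi\rangle\le\sum_{n\in J'}H^k(n,n).
\]
The last sum therefore bounds $\|A_{J'}\|^{2k}$, and at most $4^{-k}X$ intervals have $\|A_{J'}\|>2\lambda$. These contribute $O(4^{-k}X\,2^tN)=O(X/P)$, which is acceptable since $\rho\ge\exp(-t^2)$.

The non-zero rows and columns of $A$ are indexed by marked integers. Any other interval $J'$ thus contributes at most $2\lambda$ times the number of marked integers within distance $N$ of $J'$. The total is $O(\lambda\rho X)$.
\end{proof}

\section{A sieving argument}\label{sec:sieve}

We first turn triples into values of $f$.

\begin{proof}[Proof of Theorem~\ref{T3}]
A polynomial $F$ of degree at most two and discriminant $\delta$ satisfies
\begin{equation}\label{id2}
  4F(c)F(c+d)=d^2(h^2-\delta),\qquad h=2F(c)/d+F'(c).
\end{equation}
For general $f$, take $c_1=0$ and
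\[
  F(c)=(1-f_1+f_2f_0)c^2+(f_1-2)c+1,
\]
which has discriminant $\delta$. If $f$ is as in Theorem~\ref{T2}, take instead $F=f$, and choose $c_1$ with $f(c_1)$ even.

In both cases $F$ has a root modulo each $\ell\in\PP$, because $\delta$ is a non-zero square modulo $\ell$. Choose $c_0\in\mathbb Z$ with $\ell\mid F(c_0)$ for all $\ell\in\PP$. Let $\mathcal T$ be the set of triples $(n,d)$ for which $c=c_0+n$ satisfies $X<c\le2X$ and $c\equiv c_1\pmod M$. By~(\ref{many}), $|\mathcal T|\gg\Delta\rho X$. For these triples $d\equiv1\pmod M$, and $d\mid F(c+ud)$ for $u=0,1,2$.

Fix a primitive root $\gamma$ modulo $p$. For $X<m\le3X$ we have $0<|F(m)|<p$, so we may write
\[
  F(m)\equiv\gamma^{\epsilon(m)}s(m)^2\pmod p,\qquad\epsilon(m)\in\{0,1\},\quad s(m)\in\mathbb F_p^*.
\]

For general $f$, take $(u,u')=(0,1)$. Since $c\equiv0$ and $F(c)\equiv d\equiv1\pmod{f_2}$, the integer $h$ in~(\ref{id2}) has the form $2f_2x+f_1$. Then
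\[
  f_2d^2f(x)=F(c)F(c+d).
\]
Let $I\subset\mathcal T$ be the set on which $(\epsilon(c),\epsilon(c+d))$ takes its most frequent value.

If $f$ is as in Theorem~\ref{T2}, then $2d\mid f(c)$ as well. For each of the three choices of $u<u'$, identity~(\ref{id}) gives an integer $x$ with
\[
  (u'-u)^2d^2f(x)=f(c+ud)f(c+u'd).
\]
Two of $\epsilon(c),\epsilon(c+d),\epsilon(c+2d)$ are equal. So we can choose $u<u'$ and $\epsilon_0$ such that $\epsilon(c+ud)=\epsilon(c+u'd)=\epsilon_0$ on at least a sixth of $\mathcal T$. Let $I$ be this subset.

In both cases $|I|\gg\Delta\rho X$. Each element of $I$ gives an integer $x\ll X^2$ with
\[
  f(x)\equiv\kappa w^2\pmod p,\qquad w=s(c+ud)\,s(c+u'd)\,d^{-1},
\]
where $\kappa$ is fixed. In the second case $\kappa$ is a square, and we multiply $w$ by a constant to make $\kappa=1$.

Up to a constant of modulus one, $\sum_I\chi(w)$ is a sum of the kind in Theorem~\ref{T5}, with $\psi=\overline\chi$. Indeed, the conditions on $\epsilon$, and the congruence $c+ud\equiv c_1+u\pmod M$, can be absorbed into $\Phi$ and $\Psi$. The sum is therefore $O(0.8^j|I|)$, and $0.8^j\le(\log p)^{-B-1}$.
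\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Apply Theorem~\ref{T3} with $B$ a large absolute constant. Write $a\kappa=\gamma^h$ and $w_i=\gamma^{n_i}$. If $h$ is even, put $h_1=h/2$. Otherwise choose $h_1$ with $2h_1\equiv h$ modulo the odd part of $p-1$. Put $m_i=h_1+n_i$.

Suppose that $(m_i,p-1)=1$. Then $af(x_i)=\gamma^{h+2n_i}$ has order $p-1$ if $h$ is odd, and order $(p-1)/2$ if $h$ is even. When $\kappa=1$, the integer $h$ is odd exactly when $a$ is a non-residue. So both theorems follow once we find one such $i$.

By Theorem~\ref{T3} and orthogonality, each divisor $d$ of $p-1$ satisfies
\[
  \#\{i\in I:d\mid m_i\}=|I|/d+O\bigl(|I|(\log p)^{-B}\bigr).
\]
Put $z=(\log p)^2$, and sift the $m_i$ by the primes $q\mid p-1$ with $q<z$. By the fundamental lemma~\cite[Lemma 6.3]{IK}, there is an absolute constant $C$ such that the number of survivors is at least
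\[
  \frac{|I|}2\prod_{q<z}\Bigl(1-\frac1q\Bigr)-O\bigl(z^C|I|(\log p)^{-B}\bigr).
\]
With $B=2C+2$ this is $\gg|I|/\log\log p$. At most $\log p$ primes $q\ge z$ divide $p-1$, and together they remove $O(|I|/\log p)$ indices. Hence some $m_i$ is coprime to $p-1$.
\end{proof}

\section{Conclusion}\label{sec:end}

The factor $2$ that separates Theorem~\ref{T2} from~(\ref{sun}) has a definite source. The quadratic character is trivial on the factor $d^2$ in~(\ref{id}), so our argument says nothing about it beyond the pigeonhole principle. To prove Sun's conjecture for large $p$, it would suffice to show that $F(c)$ and $F(c+d)$ have opposite quadratic characters for a proportion $(\log p)^{-C}$ of the triples in $\mathcal T$, with $C$ independent of $B$. We have not been able to show this.

We have made no attempt to optimise the exponent $140$. Any fixed zero-free half-plane would serve in place of Theorem~\ref{T4}, with smaller savings in Lemmas~\ref{bil} and~\ref{rich}. The results are asymptotic, and do not narrow the finite range that remains open in Grosswald's conjecture.

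\end{document}
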